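\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\lcp}{\leq_{\mathrm{cp}}}

\title[Absorption for inclusions of finite index]
{Tensorial absorption for inclusions of $C^*$-algebras of finite index without the Rokhlin property}
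\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P\subset A$ be separable C*-algebras, let $E\colon A\to P$ be a conditional expectation of finite Pimsner--Popa index, and let $\cD$ be strongly self-absorbing. For unital inclusions of finite Watatani index, Osaka and Teruya proved that $\cD$-absorption passes from $A$ to $P$ when $E$ has the Rokhlin property. We determine the algebras $\cD$ for which no such hypothesis is needed.
\begin{enumerate}
\item If $\cD$ is $\cZ$ or $\cO_\infty$, then $A$ is $\cD$-absorbing if and only if $P$ is. The algebras need not be unital, simple or nuclear, and $E$ need not have a quasi-basis.
\item For every other $\cD$, whether or not it satisfies the UCT, both implications fail for inclusions of unital Kirchberg algebras of index $6$.
\end{enumerate}
For $\cD=\cZ$ or $\cO_\infty$, the method also shows that every action of a finite group on a separable $\cD$-absorbing C*-algebra absorbs the trivial action on $\cD$, and that inclusions of finite depth between such algebras split off a copy of $\cD$.
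\end{abstract}

\maketitle

\section{Introduction}

Following Toms and Winter \cite{TW}, we call a separable unital C*-algebra $\cD\neq\C$ \emph{strongly self-absorbing} if the map $d\mapsto d\otimes1$ is approximately unitarily equivalent to an isomorphism of $\cD$ onto $\cD\otimes\cD$. Such an algebra is simple and nuclear. A C*-algebra $A$ is \emph{$\cD$-absorbing} if $A\otimes\cD\cong A$. Absorption of the Jiang--Su algebra $\cZ$ and of the Cuntz algebra $\cO_\infty$ are the basic regularity hypotheses of classification theory, so one wants to know which constructions preserve them. The corresponding property of $\mathrm{II}_1$ factors is the McDuff property. Pimsner and Popa \cite{PP} showed that a factor and a subfactor of finite index either both have it or both lack it.

The known results for inclusions of C*-algebras require some form of the Rokhlin property. Hirshberg and Winter \cite{HW} treated crossed products by Rokhlin actions. Osaka and Teruya \cite[Theorem~3.3]{OT1} proved that $\cD$-absorption passes from a separable unital algebra $A$ to a subalgebra $P$ if there is an expectation $A\to P$ of finite Watatani index with the Rokhlin property; see also \cite{BS}. For simple nuclear algebras and $\cD=\cZ$, this hypothesis was relaxed to the tracial Rokhlin property in \cite{OT2} and to the weak tracial Rokhlin property in \cite{LO}. More is known for inclusions coming from groups. Actions of countable amenable groups on simple separable unital nuclear $\cZ$-absorbing algebras are always equivariantly $\cZ$-absorbing, by Szab\'o \cite{Sz2} in the purely infinite case and by the recent preprints \cite{OA2,Ga} in the stably finite case.

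In this paper we prove the full analogue of the Pimsner--Popa theorem. For an arbitrary inclusion $P\subset A$ of separable C*-algebras of finite index, and for $\cD=\cZ$ or $\cO_\infty$,
\[
A\otimes\cD\cong A\quad\Longleftrightarrow\quad P\otimes\cD\cong P
\]
(Theorem~\ref{thm:main}). Neither implication holds for any other strongly self-absorbing algebra (Theorem~\ref{thm:sharp}). Thus the Rokhlin property can be deleted from the theorem of Osaka and Teruya for exactly these two algebras.

One ingredient is the recent solution by OpenAI \cite{OA1} of a problem of Kirchberg and R\o rdam \cite{KR}: a separable unital C*-algebra is $\cZ$-absorbing if its central sequence algebra has no characters. To use it we have to overcome two obstacles. First, passing to central sequences retains the Pimsner--Popa inequality but not a quasi-basis, and that inequality alone does not exclude characters or traces. Indeed, $\C\oplus B(\ell^2)\subset B(\C\oplus\ell^2)$ has finite index, although the larger algebra contains $\cO_\infty$ unitally. Second, if $E$ has no quasi-basis, then there is no dual expectation with which to go up from $P$ to $A$.

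In Section 2 we introduce inclusions of locally finite index, which deal with the second obstacle. Section 3 contains the result of \cite{OA1}, with a proof, and a consequence for $\cO_\infty$. In Section 4 we prove the key proposition, which deals with the first obstacle, and deduce the main theorem. Section 5 treats the remaining algebras $\cD$. The last section concerns finite group actions and inclusions of finite depth.

\section{Finite index and central sequences}

We write $\Phi\lcp\Psi$ if $\Psi-\Phi$ is completely positive. A unital subalgebra always contains the unit of the larger algebra.

\begin{dfn}
A conditional expectation $E\colon A\to P$ has \emph{finite index} if there is $\lambda>0$ such that $E(x)\geq\lambda x$ for all $x\in A_+$.
\end{dfn}

Every expectation of finite Watatani index, that is, with a finite quasi-basis, has finite index in this sense \cite{Wa}. By a theorem of Frank and Kirchberg \cite{FK}, $E$ has finite index if and only if
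\begin{equation}\label{eq:PP}
\id_A\lcp LE\qquad\text{for some }L\geq1 .
\end{equation}

Let $A$ be separable. We regard $A$ as the constant sequences in $A^\infty=\ell^\infty(\N,A)/c_0(A)$. Following Kirchberg \cite{Ki}, we put
\[
\Ann(P)=\{y\in A^\infty: yP=Py=0\},\qquad F(P,A)=(A^\infty\cap P')/\Ann(P),
\]
and $F(A)=F(A,A)$. Any sequential approximate unit of $P$ represents the unit of $F(P,A)$. If \eqref{eq:PP} holds, then
\[
\|x(1-p)\|^2\leq L\|(1-p)E(x^*x)(1-p)\|\qquad(x\in A,\ p\in P_+),
\]
so an approximate unit of $P$ is one for $A$. Hence $\Ann(P)=\Ann(A)$, and we have unital inclusions
\[
F(P)\subset F(P,A)\supset F(A).
\]

We use the following form of the absorption criterion of \cite{Ki,TW}.

\begin{thm}[{\cite[Section~3]{Sz1}}]\label{thm:criterion}
Let $\cD$ be strongly self-absorbing, and let $\alpha$ be an action of a countable group on a separable C*-algebra $A$. Then $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\cD$ if and only if $\cD$ embeds unitally into $F(A)^\alpha$. In particular, $A$ is $\cD$-absorbing if and only if $\cD$ embeds unitally into $F(A)$.
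\end{thm}

For the rest of this section, $A$ is separable and $E\colon A\to P$ satisfies \eqref{eq:PP}. If $\eta\colon\N\to\N$ tends to infinity, then $(y_k)\mapsto(y_{\eta(k)})$ induces a unital endomorphism $\rho_\eta$ of $F(P,A)$ which preserves $F(P)$ and $F(A)$. The next lemma is the usual fast and slow reindexing.

\begin{lem}\label{lem:reindex}
Let $S\subset F(P,A)$ be separable, and let $B$ be a separable subset of $F(A)$ or of $F(P)$. Then $\rho_\eta(B)$ commutes with $S$ for some $\eta$.
\end{lem}

\begin{proof}
Let $(b^i_k)_k$ and $(y^j_k)_k$ represent dense sequences in $B$ and $S$. If $B\subset F(A)$, choose $\eta(k)\geq k$ with $\|[b^i_{\eta(k)},y^j_k]\|<1/k$ for $i,j\leq k$. If $B\subset F(P)$, take $b^i_k\in P$ and choose $k_1<k_2<\cdots$ with $\|[b^i_n,y^j_k]\|<1/n$ for $i,j\leq n$ and $k\geq k_n$. Then put $\eta(k)=n$ for $k_n\leq k<k_{n+1}$.
\end{proof}

We say that a unital C*-algebra $N$ \emph{has commuting copies} if, for all separable unital subalgebras $B_1,B_2\subset N$, there is a unital *-homomorphism $B_1\to N\cap B_2'$. By Lemma~\ref{lem:reindex} with $P=A$, every unital subalgebra of $F(A)$ which is invariant under all $\rho_\eta$ has commuting copies.

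The following notion replaces an expectation by a decreasing family of partially defined maps.

\begin{dfn}\label{dfn:local}
Let $N\subset M$ be a unital inclusion of C*-algebras. Consider completely positive maps $\Psi\colon M_\Psi\to N$, each defined on a unital C*-subalgebra $M_\Psi\subset M$. Write $\Psi'\preceq\Psi$ if $M_{\Psi'}\supset M_\Psi$ and $\Psi'|_{M_\Psi}\lcp\Psi$. The inclusion has \emph{locally finite index} if there are $L\geq1$ and a nonempty family $\cF$ of such maps with the following properties.
\begin{enumerate}
\item[(a)] For $\Psi\in\cF$ we have $\|\Psi(1)\|\leq L$, and $\id\lcp\Psi$ as maps $M_\Psi\to M$.
\item[(b)] Each $\Psi\in\cF$ is a bimodule map over $M_\Psi\cap N$.
\item[(c)] For every separable $S\subset M$ and all $\Psi_1,\Psi_2,\ldots\in\cF$, there is $\Psi\in\cF$ with $S\subset M_\Psi$ and $\Psi\preceq\Psi_j$ for all $j$.
\end{enumerate}
\end{dfn}

If $\cE\colon M\to N$ is a conditional expectation with $\id\lcp L\cE$, then we may take $\cF=\{L\cE\}$.

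\begin{prp}\label{prp:local}
Both $F(P)\subset F(P,A)$ and $F(A)\subset F(P,A)$ have locally finite index.
\end{prp}

\begin{proof}
Applying $E$ in each coordinate gives an expectation $F(P,A)\to F(P)$ which satisfies \eqref{eq:PP}. This proves the first assertion. For the second we average over an infinite basis in the bidual, as in \cite{BDH,Iz}, and then truncate the average slowly.

\emph{Step 1: the average.} With the inner product $E(a^*b)$, the algebra $A$ is a countably generated Hilbert $P$-module, and the module norm is equivalent to the C*-norm. By Kasparov's stabilization theorem it is a direct summand of the standard module over the unitization of $P$. Let $x_1,x_2,\ldots\in A$ be the projections of the standard basis vectors. For $a\in A$ we then have
\[
a=\sum_ix_iE(x_i^*a)
\]
in norm, and the infinite matrix $G(a)=[E(x_i^*ax_j)]$ has norm at most $\|a\|$. Also $\|[E(x_i^*x_j)]\|\leq1$, so \eqref{eq:PP} gives
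\[
\Bigl\|\sum_{i\leq n}x_ix_i^*\Bigr\|=\|[x_i^*x_j]_{i,j\leq n}\|\leq L .
\]
For a finitely supported function $t\colon\N\to[0,1]$ and $y\in A^\infty$, put $\Phi_t(y)=\sum_it(i)x_iyx_i^*$. This is a completely positive map of norm at most $L$. We write $\Phi_n$ when $t$ is the indicator function of $\{1,\dots,n\}$.

In the universal representation of $A^\infty$, the row $x=(x_1,x_2,\dots)$ is a bounded operator. It satisfies $ax=xG(a)$, and hence $x^*a=G(a)x^*$, for $a\in A$. If $y\in A^\infty\cap P'$, then $y\otimes1$ commutes with $G(a)$. Therefore the strong limit $x(y\otimes1)x^*$ of $\Phi_n(y)$ commutes with $a$. That is,
\begin{equation}\label{eq:weak}
[\Phi_n(y),a]\to0\ \text{ weakly in }A^\infty\qquad(y\in A^\infty\cap P',\ a\in A).
\end{equation}

\emph{Step 2: truncation.} Call a sequence $\bt=(t_k)$ of such functions \emph{admissible} if, for each $i$, we have $t_k(i)=1$ for all large $k$. It defines a completely positive map
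\[
\Psi_\bt\colon A^\infty\to A^\infty,\qquad\Psi_\bt((y_k)_k)=(\Phi_{t_k}(y_k))_k ,
\]
of norm at most $L$, and $\Phi_n\lcp\Psi_\bt$ for all $n$. Let $C\subset A^\infty\cap P'$ be a separable C*-subalgebra. Call $(C,\bt)$ a \emph{good pair} if $\bt$ is admissible, $\Psi_\bt(C)\subset A^\infty\cap A'$, and $\Psi_\bt|_C$ is a bimodule map over $C\cap A'$. We claim that, given $C$ and admissible sequences $\bt^1,\bt^2,\dots$, there is a good pair $(C,\bt)$ with $\Psi_\bt\lcp\Psi_{\bt^j}$ for all $j$.

Choose dense sequences $(y^j)$ in $C$, $(c^j)$ in $C\cap A'$ and $(a^j)$ in $A$, and fix representing sequences for $y^j$ and $c^j$. By \eqref{eq:weak} and Mazur's theorem, for each $n$ there is a convex combination $\Phi_{r_n}$ of the maps $\Phi_l$, $l\geq n$, such that $\|[\Phi_{r_n}(y^i),a^j]\|<1/n$ for $i,j\leq n$. Note that $r_n=1$ on $\{1,\dots,n\}$, and that $\Phi_{r_n}(c^jy^i)=c^j\Phi_{r_n}(y^i)$. Hence there are $k_1<k_2<\cdots$ such that, for $k\geq k_n$ and $i,j\leq n$,
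\[
\|[\Phi_{r_n}(y^i_k),a^j]\|<\tfrac1n,\qquad
\|\Phi_{r_n}(c^j_ky^i_k)-c^j_k\Phi_{r_n}(y^i_k)\|<\tfrac1n,\qquad r_n\leq t^j_k .
\]
Putting $t_k=r_n$ for $k_n\leq k<k_{n+1}$ proves the claim. (The right module property follows from the left one by taking adjoints.)

\emph{Step 3: passing to the quotient.} Let $(C,\bt)$ be a good pair such that $C$ contains a lift of the unit of $F(P,A)$. Every $y\in C\cap\Ann(A)$ is a product $y_1y_2$ of elements of $C\cap\Ann(A)\subset C\cap A'$, so $\Psi_\bt(y)=y_1\Psi_\bt(y_2)\in\Ann(A)$. Thus $\Psi_\bt$ induces a completely positive map from the image of $C$ in $F(P,A)$ to $F(A)$. Let $\cF$ be the family of all maps obtained in this way. Condition (b) holds because the preimage of $F(A)$ in $A^\infty\cap P'$ is $A^\infty\cap A'$, and (c) holds by Step 2. It remains to prove the domination in (a).

Let $p\in P$ be a positive contraction. The column $c=(E(x_i^*p))_{i\leq n}$ is a contraction with entries in $P$. Put $x^{(n)}=(x_1,\dots,x_n)$ and $p_n=x^{(n)}c$, so that $p_n\to p$. For $y\in A^\infty\cap P'$ we have
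\[
\Phi_n(y)-p_nyp_n^*=x^{(n)}(1-cc^*)^{1/2}(y\otimes1_n)(1-cc^*)^{1/2}x^{(n)*}.
\]
Since $\Phi_n\lcp\Psi_\bt$, it follows that $y\mapsto\Psi_\bt(y)-pyp$ is completely positive on $A^\infty\cap P'$.

Now let $y\in M_m(C)_+$ and $h=\Psi_\bt(y)-y$, and let $P$ act diagonally. For $b\in P_+$ we have $bhb\geq b(pyp-y)b$. Letting $p$ run through an approximate unit gives $bhb\geq0$. Since $h$ commutes with $b$, its negative part satisfies $h_-b=bh_-=0$. So $h_-\in M_m(\Ann(P))$, and the image of $h$ in $M_m(F(P,A))$ is positive.
\end{proof}

\section{Characters and quasitraces}

We write $[a]$ for the Cuntz class of a positive element $a$, and $I_{2,3}$ for the dimension drop algebra with fibres $M_2$ and $M_3$ at the endpoints. Tensor products in this section are maximal, and order zero maps are completely positive contractions.

The following theorem is due to OpenAI. Since \cite{OA1} is a recent preprint, we include a proof, for which we claim no originality. Step 2 goes back to \cite{KR}, and Step 3 follows the same plan as \cite{OA1}.

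\begin{thm}[{\cite[Theorem~1.2]{OA1}}]\label{thm:char}
If $B$ is a unital C*-algebra without characters, then there is a unital *-homomorphism from $I_{2,3}$ to a finite tensor power of $B$.
\end{thm}

\begin{proof}
Irreducible representations of $B^{\otimes l}$ have dimension at least $2^l$. So Glimm's lemma and compactness of the primitive ideal space give the following fact; see \cite[Section~5]{RR}.
\begin{enumerate}
\item[(G)] For each $m$ there are finitely many order zero maps $\theta_1,\dots,\theta_k$ from $M_m$ to a tensor power of $B$ such that $[1]\leq\sum_i[\theta_i(e_{11})]$.
\end{enumerate}

\emph{Step 1: for each $k$, some tensor power contains $k$ pairwise orthogonal full positive elements.} The unit lies in the algebraic ideal generated by the commutators. Hence there are self-adjoint contractions $h_1,\dots,h_r\in B$ and $c>0$ such that, in every nonzero quotient of $B$, some $h_j$ has spectrum of diameter at least $c$. In $B^{\otimes n}$, let $H_j$ be the average of the $n$ copies of $h_j$, and put $S=\sum_jH_j^2$.

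Let $Q$ be a simple quotient of $B^{\otimes n}$, and let $B_i\subset Q$ be the image of the $i$th factor. In an irreducible representation of $Q$ the $B_i$ generate commuting factors, so their algebraic tensor product embeds in $Q$. By minimality of the spatial norm, every product $\sigma$ of states of the $B_i$ is a state of $Q$. Put $\mu=(\sigma(H_j))_j\in\R^r$. For the GNS vector $\xi$ of $\sigma$ we have $\|(H_j-\mu_j)\xi\|\leq n^{-1/2}$. So $|\mu|^2$ is within $2rn^{-1/2}$ of the spectrum of $S$ in $Q$.

The possible vectors $\mu$ form a convex set. It contains a segment of length $c/r$, because some $h_j$ has spectrum of diameter at least $c$ in at least $n/r$ of the $B_i$. By the parallelogram law, the numbers $|\mu|^2$ fill an interval of length $\ell=c^2/(4r^2)$. For $1\leq i\leq k$, let $g_i\geq0$ be a continuous function on $\R$ which is nonzero exactly on $((i-1)\ell/k,i\ell/k)+\ell\Z$. If $2rn^{-1/2}<\ell/(2k)$, then $f_i=g_i(S)$ is nonzero in every $Q$. So the $f_i$ are full and pairwise orthogonal.

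\emph{Step 2: a full order zero map.} Apply (G) with $m=2$. Then $\sum_i\theta_i(e_{12})\otimes f_i$ is full and has square zero. After replacing $B$ by a tensor power, we thus have an order zero map $\ph\colon M_2\to B$ with $\ph(1)$ full. Choose $\delta>0$ such that $e=(\ph(1)-\delta)_+$ is full. Applying the function $\min(t/\delta,1)$ to $\ph$, we may assume that $\ph(1)e=e$. The element $e$ commutes with $\ph(M_2)$. Fix $m$ with $[1]\leq m[e]$.

\emph{Step 3: comparison.} By (G), there are positive elements $z_1,\dots,z_k$ in a tensor power $B_0$ of $B$ with $2m[z_i]\leq[1]\leq\sum_j[z_j]$. In $B^{\otimes k}$, let $\ph_i$ and $e_i$ be the copies of $\ph$ and $e$ in the $i$th factor, and put $q_i=1-\ph_i(1)$ and $q=q_1\cdots q_k$.

There is an order zero map $\psi\colon M_2\to C^*(\ph_1(M_2),\dots,\ph_k(M_2))$ with $1-\psi(1)=q$. By induction it suffices to see this for the universal pair of commuting order zero maps. These are $t_1(a\otimes1)$ and $t_2(1\otimes a)$ in $C([0,1]^2,M_2\otimes M_2)$. For them take $\psi(a)=(t_1+t_2-t_1t_2)u_s(a\otimes1)u_s^*$, where $s=t_2/(t_1+t_2)$ and $(u_s)$ is a unitary path from $1$ to the flip.

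Put $b=\psi(e_{11})$ and $y_i=e_i\prod_{j\neq i}q_j$. The $y_i$ are pairwise orthogonal, commute with $\psi(M_2)$, and satisfy $\psi(1)y_i=y_i$. Hence $[q]\leq m[y_i]=2m[y_ib]$, and $b$ acts as a unit on $\sum_iy_ib$. In $B^{\otimes k}\otimes B_0$ we obtain
\[
[q\otimes1]\leq\sum_i[q\otimes z_i]\leq\sum_i2m[y_ib\otimes z_i]\leq\sum_i[y_ib\otimes1]\leq[(b-\tfrac12)_+\otimes1].
\]
By \cite[Proposition~5.1, (ii)$\Rightarrow$(iv)]{RW}, an order zero map $\psi$ from $M_2$ to a unital C*-algebra with $[1-\psi(1)]\leq[(\psi(e_{11})-\frac12)_+]$ yields a unital *-homomorphism from $I_{2,3}$ to that algebra. This implication does not use stable rank one. Apply it to $\psi\otimes1$.
\end{proof}

By a \emph{quasitrace} we mean a normalized $2$-quasitrace. We recall some facts from \cite{BH}; see also \cite{Ha,MR}. A quasitrace $\tau$ on a unital C*-algebra $N$ is order preserving, is linear on commutative subalgebras, and defines a dimension function $d_\tau$. The set $\{x:\tau(x^*x)=0\}$ is a closed ideal, and $\tau$ induces a faithful quasitrace on the quotient. If $N$ has no quasitrace, then $M_k(N)$ is properly infinite for some $k$.

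\begin{cor}\label{cor:embed}
Let $N$ be a unital C*-algebra which has commuting copies.
\begin{enumerate}
\item If $N$ has no character, then $\cZ$ embeds unitally into $N$.
\item If $N$ has no quasitrace, then $\cO_\infty$ embeds unitally into $N$.
\end{enumerate}
\end{cor}

\begin{proof}
(1): The unit lies in the algebraic ideal generated by the commutators, so some separable unital subalgebra of $N$ has no character. Theorem~\ref{thm:char} and repeated use of commuting copies give unital *-homomorphisms $I_{2,3}\to N$ and then $I_{2,3}^{\otimes\infty}\to N$. The algebra $I_{2,3}^{\otimes\infty}$ is $\cZ$-absorbing by \cite[Theorem~1.1]{DT}, and $\cZ$ is simple.

(2): There are $k$ and a separable unital subalgebra $B\subset N$ such that $M_k(B)$ is properly infinite. A character is a quasitrace, so (1) and commuting copies give a unital *-homomorphism $B\otimes\cZ\to N$. The Cuntz semigroup of $B\otimes\cZ$ is almost unperforated \cite[Theorem~4.5]{Ro}, and $(k+1)\cdot2[1]\leq k[1]$ in it. Hence $2[1]\leq[1]$. So the unit of $N$ is properly infinite, which is the assertion.
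\end{proof}

\section{Finite index and $\cD$-absorption}

Throughout this section $\cD$ is $\cZ$ or $\cO_\infty$. Finite index bounds $\|\sum_iv_iv_i^*\|$ for families $(v_i)$ which are almost orthonormal over the subalgebra. We shall use a character or a quasitrace of the subalgebra to build arbitrarily long such families with nested ranges, and so contradict this bound. The following lemma supplies the next member of the family.

\begin{lem}\label{lem:select}
Suppose either that $\cD=\cZ$ and $R=\C$, or that $\cD=\cO_\infty$ and $R$ is a unital C*-algebra with a faithful quasitrace $\tau$. Let $n\geq0$, let $f\colon\cD\to M_{n,1}(R)$ be bounded and linear, let $d\in R_+$ be nonzero, and let $\ep>0$. Then there are $m\geq1$, $s_1,\dots,s_m\in\cD$ and $a_1,\dots,a_m\in R$ such that
\[
s_k^*s_l=\delta_{kl}1,\qquad\Bigl\|\sum_ka_k^*da_k\Bigr\|=1,\qquad\Bigl\|\sum_kf(s_k)a_k\Bigr\|\leq\ep .
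\]
\end{lem}

\begin{proof}
Since $\cZ$ has no finite-dimensional representations, $\cZ^{**}$ has no finite type I summand. So it contains a unital copy of the hyperfinite $\mathrm{II}_1$ factor, and hence a unitary whose powers tend to $0$ in the weak* topology. By Kaplansky's density theorem for unitaries, $0$ lies in the weak closure of the unitary group of $\cZ$. In the first case we may therefore take $m=1$, $a_1=d^{-1/2}$ and a suitable unitary $s_1$.

In the second case $d_\tau(d)>0$. Choose $m$ with $m\,d_\tau(d)>n$, and isometries $s_1,\dots,s_m\in\cO_\infty$ with orthogonal ranges. Let $T\in M_{n,m}(R)$ have columns $f(s_k)$, and put
\[
h=\ep^2(d\otimes1_m)-T^*T .
\]
If $h\leq0$, then $m\,d_\tau(d)\leq d_\tau(T^*T)=d_\tau(TT^*)\leq n$, which is false. So $h_+$ has a nonzero column $a$. The element $a^*ha$ is the corresponding diagonal entry of $h_+^3$, so it is positive and nonzero. Thus $(Ta)^*Ta\leq\ep^2a^*(d\otimes1_m)a$, and the right side is nonzero. A scalar multiple of $a$ has the required properties.
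\end{proof}

The next proposition is the key to the main theorem.

\begin{prp}\label{prp:key}
Let $N\subset M$ have locally finite index, and suppose that every element of $M$ commutes with some unital copy of $\cD$ in $M$. If $\cD=\cZ$, then $N$ has no character. If $\cD=\cO_\infty$, then $N$ has no quasitrace. Consequently, if $N$ has commuting copies, then $\cD$ embeds unitally into $N$.
\end{prp}

\begin{proof}
The last assertion follows from the others by Corollary~\ref{cor:embed}. Suppose that $\tau$ is a character of $N$ in the first case, or a quasitrace in the second. Let $I=\{x\in N:\tau(x^*x)=0\}$, and let $q\colon N\to R=N/I$ be the quotient map. Take $\cF$ and $L$ as in Definition~\ref{dfn:local}. All maps denoted by $\Psi$ below belong to $\cF$, and we apply them to matrices entrywise.

\emph{Step 1: the family stabilizes modulo $I$.} We claim that there is $\Psi_0$ such that
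\begin{equation}\label{eq:stable}
q\Psi'=q\Psi\ \text{ on }M_\Psi\qquad\text{whenever }\Psi'\preceq\Psi\preceq\Psi_0 .
\end{equation}
Applying (c) to a minimizing sequence, we find $\Psi_*$ at which $\tau(\Psi(1))$ attains its infimum over $\cF$. Put $z=\Psi_*(1)$, and choose $\Psi_0\preceq\Psi_*$ with $z\in M_{\Psi_0}$. Let $\Psi\preceq\Psi_0$. By (b) we have $z\Psi(1)=\Psi(z)=\Psi(1)z$, and so
\[
\tau(z-\Psi(1))=\tau(z)-\tau(\Psi(1))\leq0 .
\]
Since $z-\Psi(1)\geq0$, this gives $q\Psi(1)=q(z)$. Thus for $\Psi'\preceq\Psi\preceq\Psi_0$ the positive map $q(\Psi-\Psi')$ on $M_\Psi$ vanishes at $1$, and hence is zero. This proves \eqref{eq:stable}.

\emph{Step 2: the almost orthonormal family.} Put $\gamma=1/(2L)$, and let $g(t)=((t-\gamma)_+/t)^{1/2}$ with $g(0)=0$. We construct $v_1,v_2,\ldots\in M$ and $\Psi_0\succeq\Psi_1\succeq\Psi_2\succeq\cdots$ such that, with $w_0=1$ and $w_n=v_ng(v_n^*v_n)$, the following hold for $n\geq1$:
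\begin{enumerate}
\item[(i)] $v_1,\dots,v_n\in M_{\Psi_n}$ and $\|[\Psi_n(v_i^*v_j)]_{i,j\leq n}\|<2$;
\item[(ii)] $\|q\Psi_n(v_n^*v_n)\|=1$;
\item[(iii)] $v_n\in w_{n-1}M$.
\end{enumerate}
We have $w_n^*w_n=(v_n^*v_n-\gamma)_+$, so $v_n^*v_n\leq w_n^*w_n+\gamma$. As $\gamma\|\Psi_n(1)\|\leq1/2$, condition (ii) implies
\begin{equation}\label{eq:nonzero}
q\Psi_n(w_n^*w_n)\neq0 .
\end{equation}
This also holds for $n=0$, because $\Psi_0(1)\geq1$.

Suppose that the construction has been carried out up to $n\geq0$. Write $w=w_n$, and let $v$ be the row $(v_1,\dots,v_n)$, which is empty if $n=0$. Choose $\ep>0$ with
\[
\max\{\|\Psi_n(v^*v)\|,3/2\}+2\ep<2 .
\]
Fix a unital copy of $\cD$ in $M$ which commutes with $w^*w$, and choose $\Psi\preceq\Psi_n$ whose domain contains it. Put $d=\Psi(w^*w)$. Then $q(d)\neq0$ by \eqref{eq:stable} and \eqref{eq:nonzero}.

Apply Lemma~\ref{lem:select} to $q(d)$ and $f(y)=q\Psi(v^*wy)$, and lift the resulting elements of $R$ to $N$. We obtain a row $s\in M_{1,m}(\cD)$ with $s^*s=1_m$ and a column $a\in M_{m,1}(N)$ such that
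\[
\|q(a^*(d\otimes1_m)a)\|=1,\qquad\|q(\Psi(v^*ws)a)\|\leq\ep .
\]
Replace $a$ by $a(1-e)$, with $e$ far out in an approximate unit of $I$. This does not change $q(a)$, and it gives in addition
\[
\|a^*(d\otimes1_m)a\|<3/2,\qquad\|\Psi(v^*ws)a\|<2\ep .
\]
Put $v_{n+1}=wsa$, so that (iii) holds. Choose $\Psi_{n+1}\preceq\Psi$ whose domain contains the entries of $a$.

Let $u$ be the row $(v,ws)$ and let $b=\diag(1_n,a)$, so that $ub=(v_1,\dots,v_{n+1})$. Since $s^*w^*ws=w^*w\otimes1_m$, condition (b) and $\Psi_{n+1}\preceq\Psi$ give
\begin{align*}
[\Psi_{n+1}(v_i^*v_j)]_{i,j\leq n+1}&=b^*\Psi_{n+1}(u^*u)b\\
&\leq b^*\Psi(u^*u)b=
\begin{pmatrix}\Psi(v^*v)&\Psi(v^*ws)a\\ a^*\Psi(v^*ws)^*&a^*(d\otimes1_m)a\end{pmatrix}.
\end{align*}
As $\Psi(v^*v)\leq\Psi_n(v^*v)$, the last matrix has norm less than $2$. This proves (i). By \eqref{eq:stable}, the inequality becomes an equality after applying $q$. Its lower right entry then gives (ii).

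\emph{Step 3: the contradiction.} Functional calculus for $v_i^*v_i$ shows that
\[
w_i^*v_iv_i^*w_i\geq\gamma\,w_i^*w_i .
\]
By (iii) and the definition of $w_n$, we have $w_n\in w_iM$ for $i\leq n$. Hence $w_n^*v_iv_i^*w_n\geq\gamma\,w_n^*w_n$ for $1\leq i\leq n$. Since $w_n\neq0$ by \eqref{eq:nonzero}, conditions (a) and (i) give
\[
n\gamma\leq\Bigl\|\sum_{i=1}^nv_iv_i^*\Bigr\|=\|[v_i^*v_j]_{i,j\leq n}\|\leq\|[\Psi_n(v_i^*v_j)]_{i,j\leq n}\|<2 .
\]
This is impossible for $n\geq4L$.
\end{proof}

\begin{thm}\label{thm:main}
Let $P\subset A$ be separable C*-algebras with a conditional expectation $E\colon A\to P$ of finite index, and let $\cD$ be $\cZ$ or $\cO_\infty$. Then $A$ is $\cD$-absorbing if and only if $P$ is $\cD$-absorbing.
\end{thm}

\begin{proof}
Suppose that one of the two algebras is $\cD$-absorbing. By Theorem~\ref{thm:criterion}, $\cD$ embeds unitally into $F(A)$ or into $F(P)$. In either case Lemma~\ref{lem:reindex} shows that every element of $M=F(P,A)$ commutes with a unital copy of $\cD$. The subalgebras $F(P)$ and $F(A)$ have commuting copies, and they have locally finite index in $M$ by Proposition~\ref{prp:local}. By Proposition~\ref{prp:key}, $\cD$ embeds unitally into both. So $P$ and $A$ are $\cD$-absorbing by Theorem~\ref{thm:criterion}.
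\end{proof}

\begin{cor}
In the situation of Theorem~\ref{thm:main}, if one C*-algebra $B$ with $P\subset B\subset A$ is $\cD$-absorbing, then all of them are.
\end{cor}

\begin{proof}
For each such $B$, the expectation $E|_B\colon B\to P$ has finite index.
\end{proof}

\begin{cor}
Let $P\subset A$ be a unital inclusion of simple separable C*-algebras of finite Watatani index. Then $A$ has finite nuclear dimension if and only if $P$ does.
\end{cor}

\begin{proof}
There are expectations from $A$ onto $P$ and from the basic construction onto $A$, and the basic construction is a corner of a matrix algebra over $P$ \cite{Wa}. So $A$ is nuclear if and only if $P$ is, and $A$ is finite-dimensional if and only if $P$ is. For infinite-dimensional simple separable unital nuclear C*-algebras, finite nuclear dimension is equivalent to $\cZ$-absorption \cite{Wi,CETWW}.
\end{proof}

\section{Other strongly self-absorbing algebras}

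Recall from \cite[Corollary~6.7]{TWW} that a strongly self-absorbing algebra satisfying the UCT is $\cZ$, $\cO_\infty$, $\cO_2$, a UHF algebra of infinite type, or the tensor product of such a UHF algebra with $\cO_\infty$. A single quasi-free action excludes all but the first two, and it also excludes any strongly self-absorbing algebra which fails the UCT.

\begin{exa}\label{exa:six}
Let $\zeta=e^{2\pi i/6}$, and let $\Z/6\Z$ act on $\cO_2=C^*(s_1,s_2)$ by
\[
\alpha(s_1)=\zeta s_1,\qquad\alpha(s_2)=\zeta^{-1}s_2 .
\]
Put $B=\cO_2\rtimes_\alpha\Z/6\Z$, with implementing unitary $u$. The canonical expectations for $\cO_2^\alpha\subset\cO_2$ and $\cO_2\subset B$ have the quasi-bases $(s_1^{*j},s_1^j)_{j=0}^5$ and $(u^j,u^{-j})_{j=0}^5$. So both have Watatani index $6$.

Let $p_j$ be the spectral projection of $u$ for $\zeta^j$. Then $s_1p_j=p_{j+1}s_1$ and $s_2p_j=p_{j-1}s_2$, and hence
\[
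p_j=s_1p_{j-1}s_1^*+s_2p_{j+1}s_2^* .
\]
The partial isometries $s_ip_j$ generate $B$, and they form a Cuntz--Krieger family for the hexagon with one edge in each direction between adjacent vertices. This graph is strongly connected and is not a single directed cycle. By the standard theory of graph algebras \cite{Ra}, its C*-algebra is a Kirchberg algebra satisfying the UCT, and so is isomorphic to $B$. Moreover, $K_0(B)$ and $K_1(B)$ are the cokernel and the kernel of multiplication by $1-t-t^{-1}$ on $\Z[t]/(t^6-1)$. Since $t^2-t+1$ divides $t^6-1$, we get
\[
K_0(B)\cong K_1(B)\cong\Z^2 .
\]
The algebra $\cO_2^\alpha\cong p_0Bp_0$ is stably isomorphic to $B$.
\end{exa}

\begin{thm}\label{thm:sharp}
For a strongly self-absorbing C*-algebra $\cD$, the following are equivalent.
\begin{enumerate}
\item $\cD$ is isomorphic to $\cZ$ or $\cO_\infty$.
\item $\cD$-absorption passes from $A$ to $P$ for every inclusion $P\subset A$ of separable C*-algebras of finite index.
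\item $\cD$-absorption passes from $P$ to $A$ for every such inclusion.
\end{enumerate}
The equivalence remains true if (2) and (3) are restricted to inclusions of unital Kirchberg algebras of Watatani index $6$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}, (1) implies (2) and (3). Conversely, assume the restricted form of (2) or (3). Since $\cD$ is simple, separable, unital and nuclear, we have $\cO_2\otimes\cD\cong\cO_2$ \cite{KP}. So one of the algebras $\cO_2^\alpha$ and $B$ of Example~\ref{exa:six} is $\cD$-absorbing. As $\cD$-absorption is invariant under stable isomorphism \cite[Section~3]{TW}, in both cases $B\otimes\cD\cong B$.

By the UCT, $B$ is $KK$-equivalent to $\C^2\oplus C_0(\R)^2$. Therefore $\cD^2\oplus C_0(\R,\cD)^2$ is $KK$-equivalent to $B\otimes\cD\cong B$. The UCT is invariant under $KK$-equivalence and passes to direct summands, so $\cD$ satisfies it. Also $(K_0(\cD)\oplus K_1(\cD))^2\cong\Z^2$. The only algebras in the list above with this property are $\cZ$ and $\cO_\infty$.
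\end{proof}

\section{Finite group actions and finite depth}

In this section $\cD$ is again $\cZ$ or $\cO_\infty$. We apply Proposition~\ref{prp:key} to smaller algebras of central sequences. For finite groups, the first result removes the hypotheses of simplicity and nuclearity from the equivariant absorption theorems of \cite{Sz2,OA2,Ga}.

\begin{thm}
Let $\alpha$ be an action of a finite group $G$ on a separable C*-algebra $A$. If one of $A$, $A^\alpha$ and $A\rtimes_\alpha G$ is $\cD$-absorbing, then all three are, and $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\cD$.
\end{thm}

\begin{proof}
The canonical expectations $A\rtimes_\alpha G\to A\to A^\alpha$ have finite index, so Theorem~\ref{thm:main} gives the first assertion. Averaging over $G$ gives an expectation $\cE\colon F(A)\to F(A)^\alpha$ with $\id\lcp|G|\cE$. The algebra $F(A)^\alpha$ is invariant under every $\rho_\eta$, so it has commuting copies. By Lemma~\ref{lem:reindex}, every element of $F(A)$ commutes with a unital copy of $\cD$. Now apply Proposition~\ref{prp:key} and Theorem~\ref{thm:criterion}.
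\end{proof}

Next we ask whether one isomorphism can exhibit the absorption for $P$ and $A$ simultaneously. This question was studied by Bisch \cite{Bi} for subfactors and by Sarkowicz \cite{Sa} for C*-algebras; see also \cite{EGJ}. For a unital inclusion of separable C*-algebras, there is an isomorphism $A\to A\otimes\cD$ carrying $P$ onto $P\otimes\cD$ if and only if $\cD$ embeds unitally into $P^\infty\cap A'$ \cite[Section~4]{Sa}.

Let $P\subset A$ be unital, let $E$ have a quasi-basis $(u_i,u_i^*)$, and suppose that $P$ has trivial centre. Then $A$ is a self-conjugate $P$-$P$ correspondence, the conjugate equations being solved by $1\mapsto\sum_iu_i\otimes u_i^*$. Thus it generates a rigid C*-tensor category $\mathcal C$ of $P$-$P$ correspondences with simple unit. The inclusion has \emph{finite depth} if $\mathcal C$ has finitely many irreducible objects up to isomorphism. We refer to \cite[Chapter~2]{NT} for standard solutions and the dimension $d(X)$.

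\begin{thm}\label{thm:depth}
Let $P\subset A$ be a unital inclusion of separable C*-algebras of finite Watatani index and finite depth, where $P$ has trivial centre. If $A$ or $P$ is $\cD$-absorbing, then there is an isomorphism $A\to A\otimes\cD$ which carries $P$ onto $P\otimes\cD$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}, $P$ is $\cD$-absorbing. We replace the average over a group by the dimension-weighted average over $\mathcal C$ which is familiar from subfactor theory.

Each $X\in\mathcal C$ is finitely generated and projective as a right module, so $X^\infty=\ell^\infty(\N,X)/c_0(X)$ equals $X\otimes_PP^\infty$. For $y\in F(P)$, left multiplication by $y$ is an endomorphism $y_X$ of this $P$-$P^\infty$ correspondence. Let $R_X\colon P\to\bar X\otimes_PX$ come from a standard solution of the conjugate equations, and put $V_X=R_X\otimes1_{P^\infty}$. Define
\[
\ph_X(y)=V_X^*(1_{\bar X}\otimes y_X)V_X\in\mathrm{End}_{P\text{-}P^\infty}(P^\infty)=F(P).
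\]
This map is completely positive, $\ph_X(1)=d(X)$, and $\ph_P=\id$. Standard solutions are unique up to a unitary, and are compatible with direct sums and tensor products. Also $y_{X\otimes Y}=y_X\otimes_{P^\infty}1_{Y^\infty}$. It follows that $\ph_X$ depends only on the isomorphism class of $X$, and that
\[
\ph_{X\oplus Y}=\ph_X+\ph_Y,\qquad\ph_{X\otimes Y}=\ph_Y\circ\ph_X .
\]
Summing over the irreducible classes, put $L=\sum_Xd(X)^2$ and $\cE=L^{-1}\sum_Xd(X)\ph_X$. Frobenius reciprocity gives $\ph_Y\circ\cE=d(Y)\cE$. So $\cE$ is a unital completely positive idempotent, and $\id\lcp L\cE$.

Let $N$ be the range of $\cE$, and let $y\in N$. The positive element $\cE(y^*y)-y^*y$ is annihilated by the faithful map $\cE$, so it is zero. Hence $N$ is a C*-algebra and $\cE$ is a conditional expectation onto it. Each $\ph_X$ is computed by applying one fixed map on $P$ in every coordinate, so $N$ is invariant under every $\rho_\eta$. By Lemma~\ref{lem:reindex} and Proposition~\ref{prp:key}, $\cD$ embeds unitally into $N$.

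It remains to show that $N$ commutes with $A$. Let $y\in N$ and $T=(1_{\bar X}\otimes y_X)V_X-V_Xy$. Since $\ph_X=d(X)\,\id$ on $N$, we have
\[
T^*T=\ph_X(y^*y)-\ph_X(y^*)y-y^*\ph_X(y)+d(X)y^*y=0 .
\]
Thus $(1_{\bar X}\otimes(y_X-1_X\otimes y))V_X=0$, and the conjugate equations give $y_X=1_X\otimes y$. In other words, $y\xi=\xi y$ for all $\xi\in X$. Taking $X=A$ gives $N\subset P^\infty\cap A'$.
\end{proof}

\begin{rmk}
Finite depth is not needed in Theorem~\ref{thm:main}, but it cannot be omitted from Theorem~\ref{thm:depth}. Let $\beta$ be the Bernoulli shift of the free group $\mathbb F_2=\langle g,h\rangle$ on $\bigotimes_{\mathbb F_2}\cZ\cong\cZ$. The inclusion
\[
P=\{\diag(x,\beta_g(x),\beta_h(x)):x\in\cZ\}\subset A=M_3(\cZ)
\]
has finite Watatani index, and $P^\infty\cap A'\cong F(\cZ)^\beta$. Gardella and Lupini \cite{GL} showed that $\beta$ is not cocycle conjugate to $\beta\otimes\id_\cZ$. By Theorem~\ref{thm:criterion}, $P^\infty\cap A'$ contains no unital copy of $\cZ$. We do not know whether Theorem~\ref{thm:depth} holds when $\mathcal C$ is only assumed to be amenable.
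\end{rmk}

\end{document}
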